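# Exact equidistribution rates for Hecke correspondences, and the pointwise fourth moment of Maass forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact exponential rate at which the iterates of a Hecke correspondence equidistribute against Hölder functions. Over $\mathbb C$ the result holds for every starting point and every Hölder exponent $\alpha\le 25/32$, without the Ramanujan–Petersson conjecture. On the supersingular locus over $\mathbb C_p$ it holds for every starting point and every exponent. The complex case rests on the bound $\sum_{t_j\le T}|\varphi_j(z)|^4\ll T^2(\log T)^6$ at every point $z$. This proves the level one case of a conjecture of Chamizo, and it yields the $\mathrm{SL}_2$ case of a conjecture of Jana and Kamber.

## 1. Introduction

Let $Y$ be the modular curve. Let $T_m(E)=\sum_{|C|=m}E/C$ be the $m$-th Hecke correspondence, of degree $\sigma(m)=\sum_{a\mid m}a$, and put $\overline T_m=T_m/\sigma(m)$. Fix $\ell\ge2$ and a starting point $x$. Define probability measures by
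$$\nu_m(f)=\overline T_mf(x),\qquad \pi_n(f)=\overline T_\ell^{\,n}f(x).$$

We give $Y(\mathbb C)=\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$ the hyperbolic distance and $Y(\mathbb C_p)$ the distance $|j(E)-j(E')|_p$. Let $[f]_\alpha$ be the $\alpha$-Hölder seminorm, and put
$$W_\alpha(\nu,\mu)=\sup\{|\nu(f)-\mu(f)|:[f]_\alpha\le1\}.$$
Thus $W_1$ is the Wasserstein distance. For $0\le s\le\frac12$ put
$$\varrho_s(m)=\frac1{\sigma(m)}\sum_{ab=m}a^sb^{1-s}.$$
For $m\ge2$ this decreases strictly in $s$, from $1$ to $\varrho(m)=\sqrt m\,d(m)/\sigma(m)$, where $d$ is the divisor function.

Let $(\varphi_j)$ be a real orthonormal basis of Hecke–Maass cusp forms for $\mathrm{SL}_2(\mathbb Z)$. Write $\frac14+t_j^2$ for the Laplace eigenvalues, with $t_j>0$, and $T_m\varphi_j=\sqrt m\,\lambda_j(m)\varphi_j$. For a prime $q$, define $\theta_j(q)\ge0$ by
$$\max(2,|\lambda_j(q)|)=q^{\theta_j(q)}+q^{-\theta_j(q)}.$$
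The Ramanujan–Petersson conjecture says that $\theta_j(q)=0$. The best known bound is $\theta_j(q)\le 7/64$, due to Kim and Sarnak [KS].

### Previous results

**Over $\mathbb C$.** Following [COU], Herrero, Menares and Rivera-Letelier [HMR, Theorem A] bound the error for smooth test functions by $O(\|\overline T_\ell\|_0^n)$. Here $\|\overline T_\ell\|_0<1$ is the norm on mean-zero $L^2$ functions, and $\varrho(\ell)\le\|\overline T_\ell\|_0\le\ell^{7/64}\varrho(\ell)$. They obtain the sharp rate only under the Ramanujan–Petersson conjecture.

**Over $\mathbb C_p$.** They find the sharp rate whenever the orbit tends to the Gauss point [HMR, Theorem B(i)]. In the remaining case, the starting point $E$ has supersingular reduction and $p\nmid\ell$. Then there is a group $(\mathbb Z_p^\times)^2\subseteq\mathbf{Nr}_E\subseteq\mathbb Z_p^\times$, and there are measures $\mu_m$ depending only on the coset $m\mathbf{Nr}_E$, such that $\pi_n-\mu_{\ell^n}\to0$ [HMR, Theorem B(ii)]. An exponential rate is proved only for locally constant functions. It is inexplicit and depends on the radius of local constancy [HMR, Theorem 5.6].

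**Fourth moments.** Chamizo [Ch] conjectured that $\sum_{t_j\le T}|\varphi_j(z)|^4\ll_{z,\varepsilon}T^{2+\varepsilon}$ for every $z$, and likewise at every fixed level. Steiner [St] reduced this to an unresolved counting problem. Assing and Humphries [AH] proved it at Heegner points.

### New results

**Theorem 1.** *Let $z\in Y(\mathbb C)$ be any starting point, and let $\mu$ be the hyperbolic probability measure.*

*(a) For every $\ell\ge2$ and $0<\alpha\le 25/32$,*
$$\lim_{n\to\infty}W_\alpha(\pi_n,\mu)^{1/n}=\varrho_{\alpha/2}(\ell).$$

*(b) Suppose that $\ell$ is a power of a prime $q$. Put $\theta(q,z)=\sup(\{0\}\cup\{\theta_j(q):\varphi_j(z)\ne0\})$. For every $0<\alpha\le1$ the limit exists and equals $\varrho_s(\ell)$, where $s=\min(\alpha/2,\frac12-\theta(q,z))$.*

*(c) For $0<\alpha\le\frac12$, we have $W_\alpha(\nu_m,\mu)=m^{-\alpha/2+o(1)}$ as $m\to\infty$ through all integers.*

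By (b), extending (a) to any larger $\alpha$ would improve the Kim–Sarnak bound. We do not determine $\|\overline T_\ell\|_0$ itself.

A point with supersingular reduction is a *formal CM point* if the endomorphism ring of its formal group is larger than $\mathbb Z_p$.

**Theorem 2.** *Let the starting point $E\in Y(\mathbb C_p)$ have supersingular reduction, and let $p\nmid\ell$. Put $D=2$ if $E$ is a formal CM point and $D=3$ otherwise.*

*(a) For every $\alpha>0$,*
$$\lim_{n\to\infty}W_\alpha(\pi_n,\mu_{\ell^n})^{1/n}=\varrho_{\min(\alpha/D,\,1/2)}(\ell).$$

*(b) The operator $\overline T_\ell:L^2_0(\mu_\ell)\to L^2_0(\mu_1)$ has norm exactly $\varrho(\ell)$.*

*(c) For $0<\alpha\le D/2$, we have $W_\alpha(\nu_m,\mu_m)=m^{-\alpha/D+o(1)}$ as $m\to\infty$ with $p\nmid m$.*

For prime $\ell$, the Wasserstein rate is therefore $2\sqrt\ell/(\ell+1)$ at formal CM points and $(\ell^{1/3}+\ell^{2/3})/(\ell+1)$ at all other supersingular points.

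**Theorem 3.** *For $T\ge2$, uniformly for $z$ in a compact subset of $\mathbb H$,*
$$\sum_{t_j\le T}|\varphi_j(z)|^4\ll T^2(\log T)^6.$$

**Corollary 4.** *Let $q$ be prime, $z\in\mathbb H$ and $\varepsilon>0$. For almost every $w\in\mathbb H$ and all large $k$, there is $\gamma\in\mathrm{SL}_2(\mathbb Z[1/q])$ with $q^k\gamma$ integral and $\operatorname{dist}(\gamma z,w)\le q^{-(1-\varepsilon)k}$.*

In the language of [JK], the Diophantine exponent $\kappa(z)$ equals $1$ for every $z$, as conjectured there. It was known that $\kappa(z)\le32/25$ for all $z$ [GGN], and that $\kappa(z)=1$ for almost all $z$ [JK] and at Heegner points [AH].

**Corollary 5.** *In Theorem 2, suppose that $\ell\in\mathbf{Nr}_E$. Let $f\not\equiv0$ be a real Hölder function on $\operatorname{supp}\mu_1$ with $\mu_1(f)=0$. Let $(E_k)$ be the Markov chain with operator $\overline T_\ell$. Uniformly in $E_0\in\operatorname{supp}\mu_1$, the sums $n^{-1/2}\sum_{k<n}f(E_k)$ converge in law to a centred Gaussian. Its variance is at least $\frac{1-\varrho(\ell)}{1+\varrho(\ell)}\mu_1(f^2)>0$.*

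This extends [HMR, Theorem C] beyond locally constant functions and excludes its zero-variance case.

### Ideas taken from elsewhere

Bounding a fourth moment by the norm of a difference of theta kernels is the method of Khayutin, Nelson and Steiner [KNS]. We use a kernel that is not of pure weight. This leads to a counting problem that can be solved with the height functions of Eskin, Margulis and Mozes [EMM].

The passage from Theorem 3 to Lemma 9(i) is as in [AH]. Splitting the walk into spheres follows Lubetzky and Peres [LP]. The upper bound in Theorem 2(b) is the classical argument of [LPS].

Throughout, $e(x)=e^{2\pi ix}$, and $K=\mathrm{SO}(2)$ carries its Haar probability measure.

## 2. A counting lemma

Let $\mathrm{SL}_2(\mathbb R)$ act on $\mathbb C^2=\mathbb R^2\oplus\mathbb R^2$, in the standard way on the first summand and trivially on the second. Put $d_S=\operatorname{diag}(S^{-1},S)$.

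For a lattice $L\subset\mathbb C^2$, let $H_i(L)^{-1}$ be the least covolume of a sublattice of rank $i$. Put $H_0=1$ and $H=\max_{0\le i\le4}H_i$. A ball of radius $R\ge1$ about $0$ contains $O(\prod_i(1+R/s_i))$ points of $L$, where the $s_i$ are the successive minima. This is $O(R^4H(L))$, so
$$\sum_{\xi\in L}e^{-\|\xi\|^2/2}\ll H(L).\tag{1}$$

**Lemma 6.** *For $S\ge1$, we have $\int_KH(d_SkL)^2\,dk\ll(\log 3S)^4H(L)^2$.*

*Proof.* Let $g\in\mathrm{SL}_2(\mathbb R)$. For $0\ne v\in\mathbb R^2$ we have $\int_K\|gkv\|^{-2}dk=\|v\|^{-2}$, because $g$ preserves area. Each $\bigwedge^i\mathbb R^4$ is an orthogonal sum of standard and trivial representations. The function $(x_r)\mapsto(\sum_r x_r^{-1})^{-1}$ is concave for positive $x_r$. Jensen's inequality, applied to the nonzero components of $v$, gives
$$\int_K\|gkv\|^{-2}dk\le\|v\|^{-2}\qquad\Big(0\neq v\in\textstyle\bigwedge^i\mathbb R^4\Big).\tag{2}$$
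Also, $g$ changes norms in $\bigwedge^i\mathbb R^4$ by a factor of at most $\|g\|$.

Write $Af(L)=\int_Kf(d_2kL)\,dk$. Let $1\le i\le3$, and let $L_0$ attain $H_i(L)$. There are two cases.

- Every other primitive sublattice of rank $i$ has covolume at least $4\operatorname{covol}L_0$. Then $d_2kL_0$ attains $H_i(d_2kL)$ for all $k$, and (2) gives $AH_i^2\le H_i^2$ at $L$.
- Some other primitive sublattice $L_1$ of rank $i$ has smaller covolume than that. The standard inequality
$$\operatorname{covol}(L_0\cap L_1)\operatorname{covol}(L_0+L_1)\le\operatorname{covol}L_0\operatorname{covol}L_1$$
(see [EMM, §5]) gives $H_i^2\le4H_{i-j}H_{i+j}$ for some $j\ge1$. Moreover $AH_i^2\le4H_i^2$.

In both cases,
$$AH_i^2\le H_i^2+16\max_{j\ge1}H_{i-j}H_{i+j}.$$
Put $\delta=1/\log3S$ and $f=\sum_{i=0}^4\delta^{i(4-i)}H_i^2$. The arithmetic–geometric mean inequality gives $\delta^{i(4-i)}H_{i-j}H_{i+j}\le\frac12\delta^{j^2}f$. Since $H_0$ and $H_4$ are invariant, $Af\le(1+24\delta)f$.

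Let $\Phi(g)=\int_Kf(gkL)\,dk$, which is bi-$K$-invariant. Let $g_n=d_2k_n\cdots d_2k_1$, with independent uniform $k_i\in K$. Then $(1+24\delta)^{-n}\Phi(g_n)$ is a positive supermartingale. Let $N$ be the first $n$ with $\|g_n\|\ge S$. Then $\|g_N\|\le2S$, so $\Phi(d_S)\le4\Phi(g_N)$.

For a unit vector $v\in\mathbb R^2$, the increments of $\log\|g_nv\|$ have conditional mean $\int_K\log\|d_2kv\|\,dk=\log\frac54$. Stopping at $\min(n,N)$ and letting $n\to\infty$ gives $\mathbb E N\le5\log2S$. Optional stopping for the supermartingale and Jensen's inequality now give
$$\Phi(d_S)\le4(1+24\delta)^{\mathbb EN}f(L)\ll f(L).$$
Finally, $\delta^4H^2\le f\le5H^2$. ∎

**Lemma 7.** *Let $R\ge1$, and let $L$ be a lattice with $H(L)\ll1$. Then*
$$\sum_{\substack{(a,b),(a',b')\in L\\ \left||a|^2-|a'|^2\right|\le2}}\exp\Big(-\frac{|a|^2+|a'|^2}{R^2}-|b|^2-|b'|^2\Big)\ll R^2(\log3R)^4.$$

*Proof.* Let $\xi=(\xi_1,\xi_2)$ and $\eta=(\eta_1,\eta_2)$ be the sum and the difference of the two vectors. The condition becomes $|\operatorname{Re}\xi_1\bar\eta_1|\le2$. Pairs with $|\xi_1|,|\eta_1|\le1$ contribute $O(1)$, by (1).

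Let $S\in\{2,4,8,\dots\}$, and consider the pairs with $S/2<\max(|\xi_1|,|\eta_1|)\le S$. By symmetry, assume that the maximum is $|\xi_1|$. Each such pair has weight at most
$$e^{-S^2/(8R^2)}e^{-(|\xi_2|^2+|\eta_2|^2)/2}.$$

Choose $\phi_0$ with $e^{i\phi_0}\xi_1>0$. Then $|\operatorname{Re}(e^{i\phi_0}\eta_1)|\le4/S$. For $|\phi-\phi_0|\le S^{-2}$ it follows that
$$|\operatorname{Im}(e^{i\phi}\xi_1)|\le1/S,\qquad|\operatorname{Im}(ie^{i\phi}\eta_1)|\le5/S.$$
Let $k_\phi$ be rotation by $\phi$. For these $\phi$, the first components of $d_Sk_\phi\xi$ and $d_Sk_{\phi+\pi/2}\eta$ are $O(1)$.

Put $N_S(\phi)=\sum_{\xi\in L}\exp(-\|d_Sk_\phi\xi\|^2/2)$. The pairs under consideration therefore contribute
$$\ll e^{-S^2/(8R^2)}S^2\int_0^{2\pi}N_S(\phi)N_S(\phi+\tfrac\pi2)\,d\phi\ll e^{-S^2/(8R^2)}S^2(\log3S)^4.$$
The last step uses Cauchy–Schwarz, (1) and Lemma 6. Now sum over $S$. ∎

## 3. Proof of Theorem 3

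Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$ and $G=\mathrm{SL}_2(\mathbb R)$. We use the coordinates
$$g=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}k$$
and the Haar measure $y^{-2}dx\,dy\,dk$. The points $z,w$ range over a fixed compact subset of $\mathbb H$.

### 3.1. The theta kernel

Identify $M_2(\mathbb R)$ with $\mathbb C^2$ by
$$2a=\gamma_{11}+\gamma_{22}+i(\gamma_{12}-\gamma_{21}),\qquad 2b=\gamma_{11}-\gamma_{22}+i(\gamma_{12}+\gamma_{21}).$$
Then $\det\gamma=|a|^2-|b|^2$. Put $U(z,w)=\sinh^2(\operatorname{dist}(z,w)/2)$. If $\det\gamma=n>0$, then
$$|b|^2=nU(i,\gamma i),\qquad |a|^2=n(1+U(i,\gamma i)).\tag{3}$$

Choose $g_z\in G$ with $g_zi=z$, and put $L_z=g_z^{-1}M_2(\mathbb Z)g_z$. These lattices lie in a compact family. For $\tau_1,\tau_2\in\mathbb H$ let
$$\Theta_z(\tau_1,\tau_2)=\sum_{(a,b)\in L_z}e(\tau_1|a|^2-\bar\tau_2|b|^2).$$

The form $\det$ is integral on $L_z$, and $L_z$ is self-dual for the associated bilinear form. Hence $\Theta_z$ is invariant under $(\tau_1,\tau_2)\mapsto(\tau_1+1,\tau_2+1)$, and Poisson summation gives
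$$\Theta_z(-1/\tau_1,-1/\tau_2)=\tau_1\bar\tau_2\,\Theta_z(\tau_1,\tau_2).$$
With $J(g,\tau)=g_{21}\tau+g_{22}$, it follows that
$$F_z(g)=\frac{\Theta_z(g\cdot iT^{-2},\,g\cdot i)}{T\,J(g,iT^{-2})\,\overline{J(g,i)}}$$
is left $\Gamma$-invariant. Write $\zeta=u+iv=k\cdot iT^{-2}$. In coordinates,
$$F_z(x,y,k)=y\,c(k)\sum_{(a,b)\in L_z}e\big(x(|a|^2-|b|^2)\big)\,e(y\zeta|a|^2)\,e^{-2\pi y|b|^2}.\tag{4}$$
Here $c$ is continuous and independent of $z$, with $|c(k)|^2=v$ and $c(1)=1/T$.

Put $F=F_z-F_w$. We bound its norm in $L^2(\Gamma\backslash G)$ from above and from below.

### 3.2. The upper bound

We claim that
$$\|F\|^2\ll(\log T)^5.\tag{5}$$

The terms $(a,b)=0$ cancel in $F$. Fix $x$ and $y\ge\sqrt3/2$, and let $f(\zeta)$ be the sum in (4) without this term. It is holomorphic on $\mathbb H$ and bounded on each half-plane $v\ge V>0$. The region $0\le x\le1$, $y\ge\sqrt3/2$ covers $\Gamma\backslash G$. So it suffices to show, for some $c_0>0$, that
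$$\int_Kv|f(\zeta)|^2dk\ll\frac{(\log T)^4}{y}\,e^{-c_0y/T^2}.\tag{6}$$
Indeed, integrating (6) against $dx\,dy$, for $z$ and for $w$, gives (5).

As $k$ varies, $\zeta$ runs over the circle $u^2=(v-T^{-2})(T^2-v)$. The measure $dk$ becomes normalized hyperbolic arc length, and the hyperbolic length of the circle is $\pi(T^2-T^{-2})$. Thus $v\,dk\asymp T^{-2}|d\zeta|$.

Nonzero vectors of $L_z$ have length $\gg1$. Hence, for some $c_1>0$,
$$|f(\zeta)|\ll e^{-c_1y\min(v,1)}\qquad\text{if }y\min(v,1)\ge\tfrac12.\tag{7}$$
So the arc $v\ge1$ contributes $O(e^{-c_1y})$ to (6), which is acceptable.

For $T^{-2}/4\le V\le1/4$, put $M(V)=\sup_{t\in\mathbb R}\int_t^{t+1}|f(u+iV)|^2du$. Majorize the indicator of $[t,t+1]$ by a constant times a Fejér kernel whose Fourier transform is supported in $[-1,1]$. This gives
$$M(V)\ll\sum_{y\left||a|^2-|a'|^2\right|\le1}\exp\big(-2\pi y(V|a|^2+V|a'|^2+|b|^2+|b'|^2)\big).$$
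If $yV\le1$, apply Lemma 7 with $R^2=1/(yV)$. If $yV>1$, use (7) instead. In both cases,
$$M(V)\ll(\log T)^4(yV)^{-1}e^{-c_1yV}.\tag{8}$$

Cover the arc $v\le1$ by the pieces $2V\le v\le4V$, with $V$ a power of $2$ in the above range. On such a piece, $|u|\le2T\sqrt V$ and $|d\zeta|\ll|du|$. Let $P_h(t)=h/(\pi(h^2+t^2))$ be the Poisson kernel. Since $|f|^2$ is subharmonic and $P_{v-V}\le3P_{3V}$,
$$|f(u+iv)|^2\le3\int_{\mathbb R}P_{3V}(t)\,|f(u+t+iV)|^2dt.$$
Since $T\sqrt V\ge\frac12$, the piece contributes
$$\ll T^{-2}\cdot T\sqrt V\,M(V)\ll\frac1{T\sqrt V}\cdot\frac{(\log T)^4}{y}\,e^{-c_1y/(4T^2)}.$$
The sum of $1/(T\sqrt V)$ over these $V$ is $O(1)$. This proves (6), and hence (5).

### 3.3. The lower bound

Write $F^{[n]}(y,k)=\int_0^1F(x,y,k)e(-nx)\,dx$. The operators $\mathsf T_n=n^{-1/2}T_n$ on $L^2(\Gamma\backslash G)$ are bounded and self-adjoint, and they commute. They satisfy
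$$(\mathsf T_nF)^{[1]}(y,k)=\sqrt n\,F^{[n]}(y/n,k).$$

Let $V_j$ be the closed subrepresentation generated by $\varphi_j$. We use two standard facts.

1. By strong multiplicity one, $V_j$ is the full joint eigenspace of the $\mathsf T_n$ with eigenvalues $\lambda_j(n)$. No Eisenstein series has these eigenvalues.

2. For smooth $\phi\in V_j$, the number $\|\phi\|^2$ is an absolute constant times $L(1,\operatorname{sym}^2\varphi_j)$ times the squared norm of $\phi$ in the Kirillov model $L^2(\mathbb R^\times,dy/|y|)$ [MV, §2.2]. Also $L(1,\operatorname{sym}^2\varphi_j)\gg1/\log(2+t_j)$ [HL, Appendix]. Applying this to the translate of $\phi$ by $k$ gives
$$\int_0^\infty|\phi^{[1]}(y,k)|^2\frac{dy}y\ll\log(2+t_j)\,\|\phi\|^2.\tag{9}$$

By approximation and Fatou's lemma, (9) holds for every $\phi\in V_j$ and almost every $k$.

We now compute the first Fourier coefficient of the projection $F_j$ of $F$ to $V_j$. Let $h_{y,k}$ be the Selberg transform of the point-pair invariant
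$$e(y\zeta)e^{-BU},\qquad B=-2\pi iy(\zeta+i).$$
Since $\operatorname{Re}B>0$, the function $h_{y,k}(t)$ is a multiple of $K_{it}(B/2)$. It decays exponentially in horizontal strips, locally uniformly in $(y,k)$.

Put $Q_j=\varphi_j(z)^2-\varphi_j(w)^2$. By (3), (4) and the pre-trace formula [Iw, Theorem 7.4],
$$(\mathsf T_nF)^{[1]}(y,k)=2y\,c(k)\Big(\sum_jh_{y,k}(t_j)Q_j\lambda_j(n)+\frac1{4\pi}\int_{\mathbb R}h_{y,k}(t)Q(t)\lambda_t(n)\,dt\Big).\tag{10}$$
Here $Q(t)=|E(z,\frac12+it)|^2-|E(w,\frac12+it)|^2$, and $\lambda_t(n)$ is the Eisenstein eigenvalue. The constant eigenfunction has cancelled. With the factors $\lambda(n)$ removed, the sum and the integral converge absolutely and locally uniformly, by the local Weyl law.

Let $\mathcal X=\prod_q[-2\sqrt q,2\sqrt q]$, the product being over all primes. Through the Hecke relations, a point $(\lambda(q))_q$ of $\mathcal X$ determines numbers $\lambda(n)$ for all $n$. These functions span the polynomials on $\mathcal X$. By Stone–Weierstrass, a finite complex measure on $\mathcal X$ is determined by its integrals against them.

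For $\psi\in C_c(\mathbb R_{>0}\times K)$, the functional $\mathcal L(\phi)=\iint\phi^{[1]}\psi\,dy\,dk$ is bounded on $L^2(\Gamma\backslash G)$. The spectral theorem gives a finite measure $\mathfrak m$ on $\mathcal X$ with
$$\mathcal L(\mathsf T_nF)=\int\lambda(n)\,d\mathfrak m,\qquad\mathfrak m(\{\lambda_j\})=\mathcal L(F_j).$$
Integrating (10) against $\psi$ gives a second finite measure with the same integrals, so the two measures agree. Compare their atoms at $\lambda_j$, and let $\psi$ vary. We obtain
$$F_j^{[1]}(y,k)=2y\,c(k)\,h_{y,k}(t_j)\,Q_j\quad\text{almost everywhere.}$$
The right side is continuous. Applying (9) and letting $k\to1$ therefore gives, for $t_j\le T$,
$$Q_j^2\int_{T^2}^{2T^2}\frac{y^2}{T^2}\,|h_{y,1}(t_j)|^2\,\frac{dy}y\ll(\log T)\|F_j\|^2.\tag{11}$$

For $k=1$ we have $B=2\pi y(1+T^{-2})$ and
$$h_{y,1}(t)=4\pi e^{-2\pi y/T^2}\int_0^\infty e^{-BU}\omega_t(U)\,dU,$$
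where $\omega_t$ is the spherical function. For real $t$ it satisfies
$$\omega_t(0)=1,\qquad|\omega_t|\le1,\qquad(U(U+1)\omega_t')'=-(\tfrac14+t^2)\omega_t.$$
Hence $\omega_t(U)\ge1-(\frac14+t^2)U$. For $T^2\le y\le2T^2$ and $|t|\le T$, this gives
$$h_{y,1}(t)\gg B^{-1}\big(1-(\tfrac14+t^2)/B\big)\gg T^{-2}.$$
So (11) yields $Q_j^2\ll T^2(\log T)\|F_j\|^2$. By Bessel's inequality and (5),
$$\sum_{t_j\le T}\big(\varphi_j(z)^2-\varphi_j(w)^2\big)^2\ll T^2(\log T)^6.$$

Finally, average over $w$ in a fixed disc inside a fundamental domain. The average of $\varphi_j(w)^2$ is $O(1)$, and there are $O(T^2)$ indices $j$. Jensen's inequality and the triangle inequality give Theorem 3. ∎

## 4. From $L^2$ bounds to exact rates

The Hecke relations give
$$\overline T_\ell^{\,n}=\sum_mw_n(m)\overline T_m,$$
where $w_n$ is a probability distribution on those $m\mid\ell^n$ for which $\ell^n/m$ is a square. The $\varrho_s(m)$ are the Eisenstein eigenvalues of the $\overline T_m$, so they satisfy the same relations. Hence $\sum_mw_n(m)\varrho_s(m)=\varrho_s(\ell)^n$.

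For $0\le s\le\frac12$ we have $m^{-s}\le\varrho_s(m)\le d(m)m^{-s}$. Therefore
$$\frac{\varrho_s(\ell)^n}{d(\ell^n)^2}\le\max_mw_n(m)m^{-s}\le\sum_mw_n(m)m^{-s}\le\varrho_s(\ell)^n.\tag{12}$$
Note that $d(\ell^n)$ grows only polynomially in $n$.

The following setting covers both of our cases. Fix $\alpha,D>0$, $0<\beta\le\frac12$ and $0<r_0\le1$, together with these data:

- a metric probability space $(X,\mu)$ with $\int\operatorname{dist}(x_0,\cdot)^{2\alpha}d\mu<\infty$ for some $x_0$;
- probability measures $\nu_m$, for $m$ in a set $\mathcal M\subseteq\mathbb N$, each supported on at most $\sigma(m)$ points;
- commuting Markov operators $A_r$, for $0<r\le r_0$, that preserve $\mu$. Each $A_rf(x)$ is the average of $f$ against an $L^2(\mu)$ density supported within distance $r$ of $x$.

We make two assumptions.

**(H1)** If $m\in\mathcal M$ and $mr^D\ge r_0^D$, then for all $f\in L^2(\mu)$,
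$$|\nu_m(A_rf)-\mu(f)|\ll_\varepsilon m^\varepsilon(mr^D)^{-\beta}\|f\|_2.$$

**(H2)** There is a set $\Omega\subseteq X$ with $\liminf_m\nu_m(\Omega)>0$ and the following property. For every finite $S\subseteq\Omega$ and every $r\le r_0$, there is $g:X\to[0,1]$ with
$$\mu(g)\ll|S|r^D,\qquad A_rg=1\text{ on }S,\qquad[A_rg]_\alpha\ll r^{-\alpha}.$$

**Proposition 8.** *Put $s=\min(\alpha/D,\beta)$. Let $n\to\infty$ through values with $\operatorname{supp}w_n\subseteq\mathcal M$, and put $\pi_n=\sum_m w_n(m)\nu_m$.*

*(i) For large $m\in\mathcal M$, we have $\sigma(m)^{-\alpha/D}\ll W_\alpha(\nu_m,\mu)\ll_\varepsilon m^{-s+\varepsilon}$.*

*(ii) We have $W_\alpha(\pi_n,\mu)\ll_\varepsilon e^{\varepsilon n}\varrho_s(\ell)^n$.*

*(iii) If $s=\alpha/D<\frac12$, then $W_\alpha(\pi_n,\mu)^{1/n}\to\varrho_s(\ell)$.*

*The upper bounds use only (H1).*

*Proof.* **Upper bounds.** Let $[f]_\alpha\le1$ and $\mu(f)=0$, so that $\|f\|_2\ll1$. Put $r_k=2^{-k}r_0$ and $f_k=f-A_{r_k}f$. Then $|f_k|\le r_k^\alpha$ and $\mu(f_k)=0$.

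Let $N$ be the largest integer with $2^{ND}\le m$. Since the $A_r$ commute,
$$f=A_{r_0}f+\sum_{k<N}\big(A_{r_{k+1}}f_k-A_{r_k}f_{k+1}\big)+f_N.$$
By (H1), for every $m\in\mathcal M$,
$$|\nu_m(f)|\ll m^\varepsilon\sum_{k\le N}2^{-k\alpha}(2^{kD}/m)^\beta+2^{-N\alpha}\ll m^{-s+2\varepsilon}.$$
This is the upper bound in (i). Averaging against $w_n$ and using (12) gives (ii).

**Lower bound in (i).** Apply (H2) with $S=\Omega\cap\operatorname{supp}\nu_m$ and $r^D=c/\sigma(m)$, where $c>0$ is a small constant. Then $\nu_m(A_rg)-\mu(A_rg)\gg1$, so $W_\alpha(\nu_m,\mu)\gg r^\alpha$.

**Lower bound in (iii).** We construct a test function that detects one sphere, and we show that the other spheres cannot cancel its contribution.

Let $m_0=m_0(n)$ maximize $w_n(m)m^{-s}$. Comparing (12) at $s$ and at $\frac12$ gives
$$m_0^{1/2-s}\ge d(\ell^n)^{-2}\big(\varrho_s(\ell)/\varrho(\ell)\big)^n,$$
so $m_0\to\infty$.

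Fix $\delta>0$, put $\eta=e^{-\delta n}$, and define $r$ by $m_0r^D=\eta$. Apply (H2) to $S=\Omega\cap\operatorname{supp}\nu_{m_0}$, and put $f=A_rg$. Since $\sigma(m_0)\ll_\ell m_0$, we have
$$f\ge0,\qquad\nu_{m_0}(f)\gg1,\qquad\mu(f)\ll\eta,\qquad\|g\|_2\ll\eta^{1/2}.$$
For every $m\in\mathcal M$, positivity and (H1) give
$$\mu(f)-\nu_m(f)\le C_\varepsilon\min\big(\eta,\ m^\varepsilon\eta^{1/2}(\eta m/m_0)^{-\beta}\big).$$
Outside the range of (H1) this still holds, because the minimum is then $\eta$.

Bound the minimum by the geometric mean with weights $1-s/\beta$ and $s/\beta$. Since $s\le\beta$, we get
$$\mu(f)-\nu_m(f)\le C_\varepsilon m^\varepsilon\eta^{1/2-s}(m_0/m)^s.$$
By the choice of $m_0$, we have $w_n(m)(m_0/m)^s\le w_n(m_0)$. Hence
$$\pi_n(f)-\mu(f)\ge w_n(m_0)\Big(\nu_{m_0}(f)-\mu(f)-C_\varepsilon\,d(\ell^n)\,\ell^{\varepsilon n}\eta^{1/2-s}\Big).$$
Choose $\varepsilon$ with $\varepsilon\log\ell<\delta(\frac12-s)$. Then the bracket is $\gg1$ for large $n$. By (12),
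$$W_\alpha(\pi_n,\mu)\gg r^\alpha w_n(m_0)=\eta^sw_n(m_0)m_0^{-s}\ge e^{-\delta sn}d(\ell^n)^{-2}\varrho_s(\ell)^n.$$
Take $n$-th roots and let $\delta\to0$. ∎

## 5. The complex case

Fix $z$, and put $\Sigma(m,T)=\sum_{t_j\le T}\lambda_j(m)^2\varphi_j(z)^2$.

**Lemma 9.** *For $T\ge1$, the bound*
$$\Sigma(m,T)\ll_\varepsilon(mT)^\varepsilon\,T^2(1+m/T^2)^{2\theta}\tag{13}$$
*holds in each of the following cases:*

*(i) for all $m$, with $\theta=\frac14$;*

*(ii) for all $m$ dividing a power of $\ell$, with $\theta=\max_{q\mid\ell}\theta(q,z)\le\frac7{64}$.*

*Proof.* (i) The Kuznetsov formula gives
$$\sum_{t_j\le T}\lambda_j(n)^2\ll(nT)^\varepsilon(T^2+n^{1/2});$$
see [Ku], or [AH, §1.3] for this form. Since $\lambda_j(m)^2=\sum_{a\mid m}\lambda_j(a^2)$, it follows that
$$\sum_{t_j\le T}\lambda_j(m)^4\ll(mT)^\varepsilon(T^2+m).$$
Now apply Cauchy–Schwarz and Theorem 3.

(ii) By (i), we may assume that $m>T^2$. Choose $m_1\mid m$ with $T^2/\ell\le m_1\le T^2$. We always have $|\lambda_j(q^a)|\le(a+1)q^{a\theta_j(q)}$. If $\theta_j(q)>0$, we also have $|\lambda_j(q^a)|\ge q^{a\theta_j(q)}$. So, whenever $\varphi_j(z)\ne0$,
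$$|\lambda_j(m)|\le d(m)(m/m_1)^\theta|\lambda_j(m')|,$$
where $m'$ is the part of $m_1$ supported on the primes with $\theta_j(q)>0$. Therefore
$$\Sigma(m,T)\le d(m)^2(m/m_1)^{2\theta}\sum_{m'\mid m_1}\Sigma(m',T).$$
Apply (i) to each term. ∎

**The hypotheses of §4.** Take $X=Y(\mathbb C)$, $D=2$, $r_0=1$ and $\alpha\le1$. Fix a nonzero smooth function $\psi\ge0$ supported in $[0,\frac14]$. Let $A_r$ be convolution with the point-pair invariant $k_r=c_r\psi(U/r^2)$, normalized to have integral $1$. These operators preserve $\mu$, and they commute with each other and with the $T_m$.

We have $\|\nabla k_r\|_1\ll r^{-1}$ and $\|\Delta k_r\|_1\ll r^{-2}$. The first bound gives (H2), with $\Omega=X$ and $g$ the indicator of the closed $r$-neighbourhood of $S$. The second shows that the Selberg transform satisfies $h_r(t)\ll\min(1,(rt)^{-2})$ for real $t$.

Let $K_r$ be the automorphic kernel of $A_r$. Then
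$$\nu_m(A_rf)=\langle f,\overline T_mK_r(z,\cdot)\rangle,\qquad\|K_r(z,\cdot)\|_2\ll r^{-1}.$$
Suppose that $mr^2\ge1$, and decompose $\overline T_mK_r(z,\cdot)$ spectrally.

- The constant part contributes $\mu(f)$.
- The continuous part has norm $\ll\varrho(m)/r\ll m^\varepsilon(mr^2)^{-1/2}$, because $|\lambda_t(m)|\le d(m)$.
- By (13), the cuspidal part has squared norm at most
$$\frac1m\sum_jh_r(t_j)^2\lambda_j(m)^2\varphi_j(z)^2\ll\frac1m\sum_{i\ge0}2^{-4i}\,\Sigma(m,2^i/r)\ll m^{2\varepsilon}(mr^2)^{2\theta-1}.$$

So (H1) holds with $\beta=\frac12-\theta$, in either case of Lemma 9.

**Proof of Theorem 1.** Lemma 9(ii) gives $\beta\ge25/64$, so Proposition 8(iii) proves (a). Lemma 9(i) gives $\beta=\frac14$, so Proposition 8(i) proves (c).

For (b), put $\theta=\theta(q,z)$. Proposition 8(ii) gives the upper bound. For the lower bound there are three cases.

- If $\alpha\le1-2\theta$ and $\alpha<1$, use Proposition 8(iii).
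- If $\alpha>1-2\theta$, then $\theta>0$. Take $\varphi_j$ with $\varphi_j(z)\ne0$ and $\theta_j(q)>0$. It is bounded and Lipschitz, it has mean zero, and
$$|\pi_n(\varphi_j)|=|\varphi_j(z)|\,\varrho_{1/2-\theta_j(q)}(\ell)^n.$$
Take the supremum over these $j$.
- If $\alpha=1$ and $\theta=0$, Kantorovich duality and Jensen's inequality give $W_1\ge W_{\alpha'}^{1/\alpha'}$ for $\alpha'<1$. Use the first case and let $\alpha'\to1$. ∎

**Proof of Corollary 4.** Apply Theorem 1(c) to $f=\operatorname{dist}(\cdot,\operatorname{supp}\nu_m)^{1/2}$. This gives $\mu(f)\ll m^{-1/4+\varepsilon/8}$. By Markov's inequality, the points at distance more than $m^{-(1-\varepsilon)/2}$ from $\operatorname{supp}\nu_m$ have measure $O(m^{-\varepsilon/8})$. Take $m=q^{2k}$ and apply the Borel–Cantelli lemma. ∎

## 6. The supersingular case

### 6.1. Background

We use the following facts; see [HMR, §5], [HMR2] and [GH].

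For each supersingular curve $e/\overline{\mathbb F}_p$, the deformation space $\widehat D_e$ of its formal group is an open unit disc. There is a map $\Pi_e$ from $\widehat D_e$ onto the residue disc of $e$ in $Y(\mathbb C_p)$. It is the quotient by $\Gamma_e=\operatorname{Aut}(e)/\{\pm1\}$, it has degree $|\Gamma_e|\le12$, and it is given by an integral power series. Weierstrass preparation therefore gives
$$\operatorname{dist}(\Pi_ey,\Pi_ey')=\prod_{\gamma\in\Gamma_e}|y'-\gamma y|_p.\tag{14}$$

Let $G_{e,e'}\subset\operatorname{Hom}(e,e')\otimes\mathbb Z_p$ be the set of isomorphisms between the formal groups. The degree extends to a multiplicative map $\deg:G_{e,e'}\to\mathbb Z_p^\times$. Each $g\in G_{e,e'}$ acts as an analytic isometry $\widehat D_e\to\widehat D_{e'}$. The action is continuous in $g$, and $\mathbb Z_p^\times$ acts trivially. For $p\nmid m$,
$$T_m(\Pi_ey)=\sum_{e'}\frac1{|\operatorname{Aut}e'|}\sum_{\substack{\phi:e\to e'\\ \deg\phi=m}}\Pi_{e'}(\phi y).\tag{15}$$

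Now write $E=\Pi_e(x)$. Put $\mathcal O=\operatorname{End}(e)$, $B=\mathcal O\otimes\mathbb Q$ and $G=G_{e,e}=\mathcal O_p^\times$. The stabilizer $G_x$ of $x$ is the automorphism group of the formal group of $E$. Thus $G_x\ne\mathbb Z_p^\times$ exactly when $E$ is a formal CM point, and $\deg G_x=\mathbf{Nr}_E$.

Finally, the Gross–Hopkins period map $\widehat D_e\to\mathbb P^1$ is étale. It is $G$-equivariant for an embedding of the division algebra $B_p$ in $M_2(\mathbb C_p)$.

### 6.2. The dimension of the orbit closure

For $0<r\le1$, let $G(r)=\{g\in G:|gx-x|_p\le r\}$. This is an open subgroup containing $G_x$.

**Lemma 10.** *The Haar measure of $G(r)$ is $\asymp r^D$.*

*Proof.* Let $v\in\mathbb C_p^2$ represent the period of $x$. The period map is étale and equivariant. So, on a small open subgroup $G_0=1+p^k\mathcal O_p$,
$$|gx-x|_p\asymp|gv\wedge v|_p.$$

The map $b\mapsto bv\wedge v$ is $\mathbb Q_p$-linear on $B_p$. Its kernel $\mathcal K$ is a division subalgebra. It embeds in $\mathbb C_p$ through the eigenvalue on $v$, so it is $\mathbb Q_p$ or a quadratic field. Since $\mathcal K\cap G_0\subseteq G_x\subseteq\mathcal K$, it is quadratic exactly when $E$ is a formal CM point. Thus $\dim_{\mathbb Q_p}B_p/\mathcal K=D$.

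All norms on $B_p/\mathcal K$ are equivalent, so $|gv\wedge v|_p\asymp\operatorname{dist}(g,\mathcal K)$. Haar measure on $G$ is a restriction of additive Haar measure on $B_p$. Hence $G(r)\cap G_0$ has measure $\asymp r^D$. Its index in $G(r)$ is at most $[G:G_0]$. ∎

### 6.3. The spectral bound

Let
$$Z=\bigsqcup_{e'}\operatorname{Aut}(e')\backslash G_{e,e'}/\mathbb Z_p^\times.$$
Give $Z$ the right $G$-invariant probability measure for which the piece indexed by $e'$ has mass proportional to $1/|\operatorname{Aut}e'|$. Composition with isogenies, as in (15), defines operators $T_m$ on $Z$ that commute with $G$.

By (14), the map $(e',g)\mapsto\Pi_{e'}(gx)$ identifies $Z/G_x$ with a compact set $X\subset Y(\mathbb C_p)$. By (15), this identification respects the $T_m$. The degree induces a map $X\to\mathbb Z_p^\times/\mathbf{Nr}_E$, whose fibres have equal measure. Let $X_m$ be the fibre over $m$. By the definition in [HMR, §5.2], $\mu_m$ is the normalized measure on $X_m$. We have $E\in X_1$, and $T_m$ sends points of $X_a$ into $X_{am}$.

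**Lemma 11.** *For $p\nmid am$, the operator $\overline T_m:L_0^2(\mu_{am})\to L^2_0(\mu_a)$ has norm at most $\varrho(m)$.*

*Proof.* The Deuring correspondence [Vo, Chapter 42] identifies $Z$ with
$$B^\times\backslash\widehat B^\times/\widehat{\mathbb Q}^\times\textstyle\prod_{q\ne p}\mathcal O_q^\times.$$
Explicitly, given $(e',g)$, choose an isogeny $\psi:e'\to e$. Put $b_p=\psi g$. For $q\ne p$, let $b_q$ carry the $q$-adic Tate module of $e$ onto the image under $\psi$ of that of $e'$. This identification preserves the measures and the Hecke operators.

So locally constant functions on $Z$ are automorphic forms for $B^\times$ that have trivial central character, are trivial at infinity, and are unramified outside $p$. The one-dimensional representations contribute the functions $\chi\circ\deg$, where $\chi$ is a character of $\mathbb Z_p^\times$ with $\chi^2=1$.

By the Jacquet–Langlands correspondence, every other constituent has the Hecke eigenvalues of a holomorphic cusp form of weight $2$ and $p$-power level. By the Eichler–Shimura–Deligne bound, the eigenvalue of $T_m$ there is at most $d(m)\sqrt m$ in absolute value.

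Now take $f\in L^2_0(\mu_{am})$, extend it by zero to $X$, and lift it to $Z$. If $\chi$ is trivial on $\mathbf{Nr}_E$, the lift is orthogonal to $\chi\circ\deg$ because $f$ has mean zero. For the other $\chi$, it is orthogonal to $\chi\circ\deg$ because it is $G_x$-invariant. The lemma follows. ∎

### 6.4. The hypotheses of §4

Call the image in $X$ of a $G(r)$-orbit in $Z$ an *$r$-cell*. The $r$-cells form a finite partition of $X$ into open sets, and these partitions are nested. By (14) and Lemma 10, each $r$-cell has diameter at most $r$ and measure $\asymp r^D$.

We have $\bigcap_rG(r)=G_x$, and $\mathbf{Nr}_E$ is open. So there is $r_0$ such that $\deg G(r)=\mathbf{Nr}_E$ for $r\le r_0$. For these $r$, each cell lies in a single $X_a$.

Let $A_r$ be averaging over $r$-cells. Fix $a$ prime to $p$, and apply §4 to $(X_a,\mu_a)$ with $\mathcal M=\mathbb N\cap a\mathbf{Nr}_E$. The distance is ultrametric, so $\operatorname{dist}^\alpha$ is a metric for every $\alpha>0$. By McShane's extension theorem, $W_\alpha$ is the same whether computed on $X_a$ or on $Y(\mathbb C_p)$.

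*Proof of (H1).* Let $m\in\mathcal M$. The function $\overline T_m(A_rf-\mu_a(f))$ is constant on the $r$-cells of $X_1$, each of which has measure $\gg r^D$. Lemma 11 gives
$$\sup_{X_1}|\overline T_mA_rf-\mu_a(f)|\ll r^{-D/2}\varrho(m)\|f\|_2\le d(m)(mr^D)^{-1/2}\|f\|_2.\tag{16}$$
So (H1) holds with $\beta=\frac12$, uniformly over starting points in $X_1$.

*Proof of (H2).* For $0<c<1$, let $\Omega$ consist of the points $\Pi_{e'}(y)\in X_a$ with $|y-\gamma y|_p\ge c$ for all $\gamma\in\Gamma_{e'}\smallsetminus\{1\}$. Each such $\gamma$ has only finitely many fixed points in the compact set $G_{e,e'}x$, and $X_a$ is infinite. So $\Omega$ is nonempty for small $c$.

Shrink $r_0$ below $c$. Then $\Omega$ is a union of $r_0$-cells, and (16) gives $\nu_m(\Omega)\to\mu_a(\Omega)>0$.

Given a finite set $S\subseteq\Omega$, let $g$ be the indicator of the union of the $r$-cells that meet $S$. Then $A_rg=g$ and $\mu_a(g)\ll|S|r^D$.

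Suppose that $g(\Pi_{e'}y)=1$ and $g(\Pi_{e'}y')=0$. Every factor in (14) exceeds $r$, because the two points lie in different cells. At most one factor is less than $c$, because $\Pi_{e'}y\in\Omega$. So the two points are at distance at least $c^{11}r$. Points in different residue discs are at distance $1$. Hence $[g]_\alpha\ll r^{-\alpha}$.

### 6.5. Proof of Theorem 2

Apply Proposition 8 to each of the finitely many cosets, treating even and odd $n$ separately. It gives (c), the upper bound in (a), and the lower bound in (a) for $\alpha<D/2$. Lemma 11 gives the upper bound in (b).

For the remaining lower bounds, put $P=\overline T_\ell$. We use the Kesten-type estimate [HMR, Lemma 4.6]:
$$\liminf_n\pi_{2n}(\{E\})^{1/(2n)}\ge\varrho(\ell).\tag{17}$$
Let $C$ be the $r$-cell of $E$, and put $f_r=\mathbf 1_C-\mu_1(C)\mathbf 1_{X_1}$. In $L^2(\mu_1)$ we have $\|f_r\|^2\le\mu_1(C)$. The function $P^{2n}f_r$ has mean zero and is constant on $C$, and $P^{2n}$ is positive semidefinite. Therefore
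$$\frac{\langle P^{2n}f_r,f_r\rangle}{\|f_r\|^2}\ge P^{2n}f_r(E)\ge\pi_{2n}(\{E\})-\mu_1(C).\tag{18}$$
Let $r\to0$ and then $n\to\infty$. By (17), the norm of $P^2$ on $L^2_0(\mu_1)$ is at least $\varrho(\ell)^2$. With Lemma 11, this proves (b).

Next, consider the functions on $X$ that are constant on $r$-cells and have mean zero on every $X_a$. They form a finite-dimensional space, on which $P$ is self-adjoint. Let $\Lambda_r$ be the largest modulus of an eigenvalue that has an eigenfunction $\phi$ in this space with $\phi(E)\ne0$.

The function $f_r$ is orthogonal to every eigenfunction that vanishes at $E$. So the left side of (18) is at most $\Lambda_r^{2n}$, and (17) gives $\sup_r\Lambda_r\ge\varrho(\ell)$.

An eigenfunction $\phi$ attaining $\Lambda_r$ is Hölder of every exponent, and
$$|\pi_n(\phi)-\mu_{\ell^n}(\phi)|=\Lambda_r^n|\phi(E)|.$$
Hence $\liminf_nW_\alpha(\pi_n,\mu_{\ell^n})^{1/n}\ge\varrho(\ell)$ for every $\alpha>0$. This completes (a). ∎

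### 6.6. Proof of Corollary 5

We use Gordin's martingale method. By (16) and Proposition 8(ii), the series $u=\sum_{k\ge0}P^kf$ converges uniformly on $X_1$. So $u$ is continuous and $f=u-Pu$. Therefore
$$\sum_{k<n}f(E_k)=\sum_{k=1}^n\big(u(E_k)-Pu(E_{k-1})\big)+O(1).$$
The sum on the right is a martingale with bounded increments. Its conditional variances are $h(E_{k-1})$, where $h=P(u^2)-(Pu)^2$ is continuous.

The same decomposition gives the weak law of large numbers for every Hölder function, uniformly in $E_0$. By uniform approximation, this law also holds for $h$.

Apply the central limit theorem for martingale arrays [HH, §3.2] along an arbitrary sequence of starting points. It gives the asserted uniform convergence, with variance
$$\mu_1(h)=\|u\|^2-\|Pu\|^2=\langle(1+P)(1-P)^{-1}f,f\rangle.$$
The lower bound on the variance follows from Theorem 2(b). ∎
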